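# Torsion and orientation in the integral theory of finite type invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over the rationals, finite type invariants of knots in integral homology spheres are classified by Jacobi diagrams. We prove that this classification fails at every odd prime. The obstruction comes from three-loop diagrams with an odd number of legs, which we identify, away from 2, with the coinvariants of $\mathrm{SL}(3;\mathbb Z)$ in a polynomial ring. We also deduce that the group of Jacobi diagrams has $p$-torsion for every odd prime $p$, and that for every $p\ge5$ there is a weight system modulo $p$ which distinguishes a chord diagram from its reverse.

## 1 Introduction

Kontsevich [Ko] proved that every rational weight system on chord diagrams is the symbol of a Vassiliev invariant of knots. Le [Le] proved the analogous theorem for integral homology spheres, using the LMO invariant [LMO]. With the clasper calculus of Goussarov and Habiro [GGP, H1], such theorems take a common form: a *surgery map*, from a space of Jacobi diagrams to a graded quotient of the finite type filtration, is an isomorphism over $\mathbb Q$.

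Much less is known over $\mathbb Z$. Three questions go back to the beginning of the subject, see Bar-Natan [BN] and Ohtsuki's problem list [O].

- Are the groups of diagrams torsion free?
- Is every diagram equal to its reverse?
- Is the surgery map injective?

Habiro [H2, Remark 1.3] proposed his refined Kirby calculus as a route to a universal finite type invariant of homology spheres over $\mathbb Z$, and possibly over any ring. In the same paper he extended that calculus to knots in homology spheres. We show that for such knots each of the three questions has a negative answer, and that the failure occurs at all odd primes.

The three answers come from one main lemma (Theorem 2.2). Roughly, it concerns three-loop trivalent graphs $\Gamma$ with coefficients in a module built from $H^1(\Gamma)$, modulo the AS and IHX relations. It says that the part on which $-1\in\mathrm{GL}(3;\mathbb Z)$ acts by $-1$ is a module of coinvariants of $\mathrm{GL}(3;\mathbb Z)$. For Jacobi diagrams the coefficients are polynomials, and these coinvariants contain torsion. For claspers in a knot complement the coefficients lie in a group ring, and these coinvariants vanish.

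For an odd prime $p$, define the odd integer
$$m_p=(3p-4)(p^2+p+1).$$

**Theorem 1.1.** *For odd $m$, the $\mathbb Z[\frac12]$-module of connected three-loop Jacobi diagrams with $m$ legs is isomorphic to*
$$H_0\big(\mathrm{SL}(3;\mathbb Z);\,\mathrm{Sym}^m(\mathbb Z[\tfrac12]^3)\big).$$
*This group is finite, and its order is divisible by $p$ when $m=m_p$. In particular, the group of Jacobi diagrams over $\mathbb Z$ has $p$-torsion for every odd prime $p$.*

Let $\mathcal A_n$ be the abelian group generated by chord diagrams with $n$ chords on an oriented circle, modulo the 4T and 1T relations. A *weight system* is a homomorphism defined on $\mathcal A_n$. The *reverse* $\bar C$ of a chord diagram $C$ is obtained by reversing the circle.

**Theorem 1.2.** *Let $p\ge5$ be a prime and $n=m_p+2$. There are a weight system $w\colon\mathcal A_n\to\mathbb F_p$ and a chord diagram $C$ such that $w(\bar C)\ne w(C)$.*

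For instance, some chord diagram with 343 chords differs from its reverse in $\mathcal A_{343}$.

**Corollary 1.3.** *For $p$ and $n$ as in Theorem 1.2, the following two statements hold.*

1. *Either some $\mathbb F_p$-valued Vassiliev invariant of order $n$ distinguishes a knot from its reverse, or Kontsevich's theorem is false over $\mathbb F_p$ in degree $n$.*
2. *Either some rational Vassiliev invariant of order $n$ distinguishes a knot from its reverse, or $\mathcal A_n$ has $p$-torsion.*

For the Goussarov–Habiro filtration we obtain an unconditional statement. Let $R$ be a commutative ring containing $\frac12$. Let $F_k$ be this filtration on the free $R$-module generated by knots in integral homology spheres, and let $B_k$ be the $R$-module of Jacobi diagrams with $k$ trivalent vertices. The surgery map
$$\psi_k\colon B_k\to F_k/F_{k+1}$$
is surjective [GGP, H1]. It is bijective when $R$ is a $\mathbb Q$-algebra, by the universality of the LMO functor [CHM].

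**Theorem 1.4.** *If an odd prime $p$ is not invertible in $R$, then $\psi_k$ is not injective for some $k\le m_p+4$. Consequently, $\psi_k$ is an isomorphism for all $k$ if and only if $R$ is a $\mathbb Q$-algebra.*

Thus, for every odd $p$, the kernel over $\mathbb Z_{(p)}$ contains an element of order $p$, and some linear form on diagrams over $\mathbb F_p$ is not the symbol of any finite type invariant.

**Remark 1.5.** The closest earlier result is the theorem of Moskovich and Ohtsuki [MO] that three-loop diagrams with an odd number of legs vanish over $\mathbb Q$. Theorem 1.1 gives a new proof of it, and we use their description of legs by polynomials. Kneissler [Kn] checked that rational invariants of order at most 12 do not detect orientation. See Kuperberg [Ku] for consequences of the orientation problem.

**Remark 1.6.** The failures of injectivity previously known to us concern the prime 2 and objects with more than one homology generator. Stanford [S] found by computer a weight system modulo 2 for two-strand string links that does not integrate. For homology cylinders, see Nozaki, Sato and Suzuki [NSS], and see Faes, Massuyeau and Sato [FMS] for recent work on torsion. In the positive direction, Boavida de Brito and Horel [BH] and Kosanović [Kos] obtain $p$-local universality for additive Vassiliev invariants in degrees at most $p+1$. Our examples have degree of order $p^3$.

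Section 2 states the main lemma, and Section 3 proves it. Theorem 1.1 is proved in Section 4, and Theorem 1.2 and its corollary in Section 5. Section 6 treats knots in integral homology spheres. Section 7 records what remains open.

## 2 Definitions and the statement of Main Lemma

Throughout, $R$ is a commutative ring containing $\frac12$. Graphs may have loops and multiple edges, and each trivalent vertex carries a cyclic order of its half-edges. The *loop number* of a connected graph is its first Betti number.

### 2.1 Jacobi diagrams

A *Jacobi diagram* is a uni-trivalent graph in which every component has a trivalent vertex. Its univalent vertices are called *legs*; they are neither labelled nor ordered. Let $B_{k,j}$ be the $R$-module generated by the diagrams with $k$ trivalent vertices and $j$ legs, modulo AS and IHX. Put $B_k=\bigoplus_jB_{k,j}$.

### 2.2 Graphs with coefficients

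Let $U$ be a functor from finitely generated free abelian groups to $R$-modules. We need two examples: the symmetric power $\mathrm{Sym}^j(H\otimes R)$ and the group ring $R[H]$.

Let $\mathcal D_r(U)$ be generated by the pairs $(\Gamma,u)$, where $\Gamma$ is a trivalent graph with $r$ vertices and $u\in U(H^1(\Gamma;\mathbb Z))$. The relations are linearity in $u$, invariance under isomorphisms, AS and IHX. The three graphs in an IHX relation contract onto one graph with a four-valent vertex. This identifies their cohomology groups, and all three terms carry the same $u$.

For an oriented edge $e$, let $y_e\in H^1(\Gamma;\mathbb Z)$ be the class of the cochain dual to $e$. These classes generate the cohomology. The relations are that $y_e$ changes sign when $e$ is reversed, and that
$$y_{e_1}+y_{e_2}+y_{e_3}=0\tag{1}$$
for the three edges leaving a vertex.

Orient the edges of $\Gamma$. Given integers $a_e\ge0$, let $D(\Gamma,a)$ be the Jacobi diagram obtained by attaching $a_e$ legs on the left of each edge $e$. The following lemma is standard, compare [MO].

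**Lemma 2.1.** *For $r>0$ there is a linear map $\pi\colon B_{r+j,j}\to\mathcal D_r(\mathrm{Sym}^j)$ with*
$$\pi D(\Gamma,a)=\Big(\Gamma,\prod_e y_e^{a_e}\Big).$$
*It is an isomorphism on the summand spanned by the diagrams all of whose components have loop number at least 2.*

*Proof.* Let $\pi$ vanish on diagrams having a component of loop number at most 1, and on diagrams in which two legs meet at a vertex. The latter diagrams are zero by AS. Every other diagram is some $D(\Gamma,a)$, up to AS.

The AS relation at the foot of a leg is the change of sign of $y_e$. Consider an IHX relation whose terms are not all sent to zero. Either none, one or two of its four outer branches are legs. In the first case it is an IHX relation of $\mathcal D_r$. In the second it is (1). In the third it says that the variables commute. Thus $\pi$ is well defined.

The same three cases show that the displayed formula, read backwards, defines an inverse on the stated summand. Here, in an IHX relation of $\mathcal D_r$, one first uses (1) to eliminate the variable of the middle edge. ∎

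### 2.3 Statement of Main Lemma

Let $K$ be the tetrahedron, with the cyclic orders given by an embedding in the oriented sphere. Put $H=H^1(K;\mathbb Z)\cong\mathbb Z^3$.

Let $\mathcal D_4^c(U)$ be the summand of $\mathcal D_4(U)$ spanned by connected graphs, that is, by the graphs of loop number 3. The automorphism $-1$ of cohomology induces an involution $u\mapsto\bar u$ of the coefficients, hence an involution of $\mathcal D_4^c(U)$. Let $\mathcal D_4^c(U)^-$ be its $(-1)$-eigenspace.

**Theorem 2.2 (Main Lemma).** *The map*
$$u\longmapsto o(u)=\tfrac12\big((K,u)-(K,\bar u)\big)$$
*induces an isomorphism*
$$U(H)\big/\big\langle\, gu-\det(g)\,u\ :\ g\in\mathrm{GL}(H),\ u\in U(H)\,\big\rangle\ \cong\ \mathcal D_4^c(U)^-.$$

## 3 Proof of Theorem 2.2

Evaluating a class on the oriented boundaries of the four faces of $K$ gives
$$H=\{(a_1,a_2,a_3,a_4)\in\mathbb Z^4:\ a_1+a_2+a_3+a_4=0\}.$$

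### 3.1 Symmetries

An automorphism of $K$ permutes the faces by some $\sigma\in S_4$, and acts on $H$ by $\operatorname{sgn}(\sigma)\sigma$. This map has determinant 1. The automorphism preserves all four cyclic orders or reverses all four. Therefore
$$(K,\operatorname{sgn}(\sigma)\sigma\cdot u)=(K,u).\tag{2}$$

Let $N$ be the *necklace*, a cycle of length four with two opposite edges doubled. Draw it in the sphere. There is a reflection preserving $N$ and each of its four faces, namely the one whose mirror crosses both bigons. It acts on $H^1(N)$ by $-1$ and reverses four cyclic orders. Therefore
$$(N,\bar u)=(N,u).\tag{3}$$

### 3.2 The IHX relation at an edge of $K$

Contract the edge of $K$ separating the faces 1 and 2. These faces become bigons. Call their edges $\alpha,\alpha'$ and $\beta,\beta'$, respectively.

The resolution of the four-valent vertex that pairs $\alpha$ with $\alpha'$ is $N$. The other two resolutions are tetrahedra. The IHX relation expresses $N$, up to sign, as the difference of the original resolution and the one with $\beta,\beta'$ interchanged at the four-valent vertex.

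Interchanging the edges $\beta$ and $\beta'$ is an automorphism of the contracted graph. It reverses the cyclic order at the trivalent end of these edges, and it acts on $H$ by the reflection
$$s(a_1,a_2,a_3,a_4)=(a_1,\,-a_2,\,a_3+a_2,\,a_4+a_2).$$
Hence the relation reads
$$\pm(N,u)=(K,u)+(K,su).\tag{4}$$
All edges of $K$ are equivalent, so every IHX relation involving a tetrahedron is of this form.

The map $s$ is Selling's move in the reduction theory of ternary quadratic forms [CS].

**Lemma 3.1.** *The group $\mathrm{GL}(H)$ is generated by $S_4$, $-1$ and $s$.*

*Proof.* Conjugating $s$ by the transposition of 1 and 4 gives
$$s'(a)=(a_1+a_2,\,-a_2,\,a_3+a_2,\,a_4).$$
Then $ss'(a)=(a_1+a_2,\,a_2,\,a_3,\,a_4-a_2)$. In the coordinates $a_1,a_2,a_3$ this is an elementary matrix. Its conjugates under $S_3$ generate $\mathrm{SL}(3;\mathbb Z)$, and $\det(-1)=-1$. ∎

### 3.3 Completion of the proof

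Let $Q$ be the quotient of $U(H)$ in Theorem 2.2. The elements $g$ satisfying $o(gu)=\det(g)\,o(u)$ for all $u$ form a subgroup of $\mathrm{GL}(H)$. It contains $-1$ by definition, it contains $S_4$ by (2), and it contains $s$ by (3) and (4). By Lemma 3.1, $o$ is defined on $Q$.

To see that $o$ is onto, suppose that $\Gamma$ has a separating edge. Choose one such that the part of $\Gamma$ on one side of it has no separating edge. The IHX relation at this edge expresses $\Gamma$ by two graphs with fewer separating edges. So $\mathcal D_4^c(U)$ is spanned by graphs without separating edges, and the only such graphs are $K$ and $N$. By (3), $N$ contributes nothing to the $(-1)$-eigenspace.

Finally, define $\kappa\colon\mathcal D_4^c(U)\to Q$ by $\kappa(K,u)=[u]$, extended by AS to the other cyclic orders on $K$, and by $\kappa=0$ on all other graphs. This respects (2), because the automorphisms of $K$ act with determinant 1. It respects (4), because $\det s=-1$. So $\kappa$ is well defined, and $\kappa(o(u))=[u]$. Hence $o$ is injective. ∎

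The map $\kappa$ is a version with coefficients of the tetrahedron class in Kontsevich's graph complex. That class belongs to the sign convention opposite to the one used for knots, and the determinant converts one convention into the other.

## 4 Proof of Theorem 1.1

Take $R=\mathbb Z[\frac12]$ and $U=\mathrm{Sym}^m$ with $m$ odd. Then $\bar u=-u$ for all $u$, so $\mathcal D_4^c(U)^-=\mathcal D_4^c(U)$. Since $\mathrm{GL}(H)=\mathrm{SL}(H)\times\{\pm1\}$, the isomorphism in Theorem 1.1 follows from Lemma 2.1 and Theorem 2.2.

Let $y_1,y_2,y_3$ be the classes of the three edges of a face of $K$. They form a basis of $H$.

Over $\mathbb Q$, the substitution $E\colon y_1\mapsto y_1+y_2$ is the exponential of $y_2\,\partial/\partial y_1$. So the image of $E-1$ consists of all multiples of $y_2$. By symmetry, the rational coinvariants vanish in positive degree. The coinvariants over $\mathbb Z[\frac12]$ are therefore finite.

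Now let $p$ be an odd prime and $q=p^3$. Consider the Moore determinant
$$L=\det\big(y_i^{\,p^{\,j-1}}\big)_{1\le i,j\le3}\in\mathbb F_p[y_1,y_2,y_3].$$
It is $\mathrm{SL}(H)$-invariant and has degree $p^2+p+1$.

The ideal $(y_1^q,y_2^q,y_3^q)$ is also invariant. The degree $3(q-1)$ part of the quotient by this ideal is a line, spanned by $(y_1y_2y_3)^{q-1}$. The group $\mathrm{SL}(3;\mathbb Z)$ is perfect, so it acts trivially on this line.

We have $m_p=3(q-1)-(p^2+p+1)$. For $P$ homogeneous of degree $m_p$, put
$$\Phi(P)=\text{the coefficient of }(y_1y_2y_3)^{q-1}\text{ in }PL.$$
Then $\Phi$ is an $\mathrm{SL}(H)$-invariant linear form with values in $\mathbb F_p$. For
$$P_p=y_1^{\,q-2}\,y_2^{\,q-1-p}\,y_3^{\,q-1-p^2},$$
only the diagonal term $y_1y_2^py_3^{p^2}$ of $L$ contributes, so $\Phi(P_p)=1$. Thus the finite group of coinvariants maps onto $\mathbb F_p$. ∎

Let $D_p$ be the tetrahedron with $q-2$, $q-1-p$ and $q-1-p^2$ legs attached to the three chosen edges. We have constructed a linear form $W=\Phi\kappa\pi$ on connected three-loop diagrams with $m_p$ legs. It takes values in $\mathbb F_p$, satisfies AS and IHX, and has
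$$W(D_p)=1.\tag{5}$$

## 5 Proof of Theorem 1.2

Let $p\ge5$ and $n=m_p+2$. Over $\mathbb Q$ one passes from Jacobi diagrams to chord diagrams by averaging over the orders of the legs. This is impossible here, since $m_p>p$. We show that a truncation of the inverse map suffices.

A *diagram on the line* is a uni-trivalent graph with totally ordered legs, in which each component has a leg. Chords are allowed. We consider diagrams with $2n$ vertices in all. "Connected" refers to the graph without the line.

We denote such a diagram by the sequence of its legs. If $[x,y]$ denotes the leg obtained by joining $x$ and $y$ at a new vertex, the STU relation reads
$$(\cdots xy\cdots)-(\cdots yx\cdots)=(\cdots[x,y]\cdots).$$

### 5.1 Connected diagrams

**Lemma 5.1.** *There is an $\mathbb F_p$-valued function $w$ on connected diagrams on the line, satisfying AS, IHX and every STU relation whose three terms are connected. On three-loop diagrams it equals $W$, applied after forgetting the order of the legs.*

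*Proof.* Let $\mathfrak f$ be the free Lie algebra over $\mathbb Q$ on $x_1,\dots,x_l$, and let $\chi\colon\mathrm{Sym}(\mathfrak f)\to U(\mathfrak f)$ be symmetrization. For $b=\{i_1<\dots<i_h\}$, let $e_b\in\mathfrak f$ be the multilinear part of $\log(e^{x_{i_1}}\cdots e^{x_{i_h}})$. Since $\chi(\exp z)=e^z$ for a Lie element $z$, we have
$$\chi^{-1}(x_1\cdots x_l)=\sum_{\mathcal P}\ \prod_{b\in\mathcal P}e_b,\tag{6}$$
where $\mathcal P$ runs over the partitions of $\{1,\dots,l\}$.

If $|b|\le4$, then $e_b$ has coefficients in $\mathbb Z[\frac16]$ as an associative polynomial. The same is true as a Lie polynomial, because the multilinear Lie polynomials over $\mathbb Z$ form a direct summand of the associative ones.

Let $D$ be connected, with legs $x_1,\dots,x_l$ in this order. For a partition $\mathcal P$, glue to the legs in each block $b$ the combination of rooted trees representing $e_b$, and regard the roots as unordered legs. This raises the loop number by $\sum_b(|b|-1)$. Let $\sigma(D)$ be the sum of those terms whose loop number is 3.

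Since $D$ has nonnegative loop number, only blocks of size at most 4 occur in $\sigma(D)$. Hence $\sigma(D)$ has coefficients in $\mathbb Z[\frac16]$. Its terms have $2n$ vertices, and therefore $m_p$ legs. Put $w(D)=W(\sigma(D))$.

The AS and IHX relations clearly hold. For STU, apply $\chi^{-1}$ to the corresponding identity in $U(\mathfrak f)$, and take the component with $m_p$ symmetric factors. If the three diagrams are connected, all the coefficients in this component lie in $\mathbb Z[\frac16]$. The multilinear part of $\mathrm{Sym}(\mathfrak f)$ is a free module over $\mathbb Z[\frac16]$, so the identity holds over that ring, as a consequence of antisymmetry and the Jacobi identity. Thus $w$ satisfies STU.

If $D$ has three loops, only the partition into singletons contributes. ∎

### 5.2 Disconnected diagrams

A diagram is a *product* if some point of the line divides its components into two nonempty sets. The next lemma is a form of the presentation of indecomposable diagrams used by Conant and Teichner [CT]. We give a proof, since no division is allowed.

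**Lemma 5.2.** *The function $w$ extends to all diagrams on the line so that it satisfies AS, IHX and STU and vanishes on products.*

*Proof.* We use induction on the number $c\ge2$ of components. Assume that $w$ has been defined on diagrams with fewer than $c$ components, vanishes on products, and satisfies all relations whose terms have fewer than $c$ components.

Fix a graph with $c$ components, and fix the order of the legs within each component. A *shuffle* is a total order extending these orders. It is *separated* if the legs of each component are consecutive. A *step* exchanges neighbouring legs $x,y$ of different components. To the step from $(\cdots yx\cdots)$ to $(\cdots xy\cdots)$ assign the increment $w(\cdots[x,y]\cdots)$, which is already defined.

*The increments along a closed path sum to zero.* The shuffles are the chambers of the braid arrangement inside an open convex cone. Hence closed paths are generated by the squares and hexagons surrounding the strata of codimension two.

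A square involves two disjoint pairs $x,y$ and $x',y'$. By STU for fewer components, its sum is the difference of two copies of $w(\cdots[x,y]\cdots[x',y']\cdots)$. A hexagon involves three neighbouring legs $x,y,z$ of different components. By STU for fewer components, its sum is the value of $w$ on
$$[[x,y],z]+[[y,z],x]+[[z,x],y],$$
which is zero by IHX.

*The increments between two separated shuffles sum to zero.* It suffices to move one leg $x$ past all the legs of another component, these legs being consecutive. The total increment is the value of $w$ on the sum of all ways of attaching $x$ to a leg of that component. This sum vanishes by AS and IHX.

There is therefore a unique function $w$ on shuffles that has the prescribed increments and vanishes on separated shuffles. By construction it satisfies STU for legs of different components.

Suppose that neighbouring legs $x,y$ belong to one component, and consider
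$$w(\cdots xy\cdots)-w(\cdots yx\cdots)-w(\cdots[x,y]\cdots).$$
When the pair passes a leg $z$ of another component, this expression changes by the value of $w$ on
$$[[z,x],y]+[x,[z,y]]-[z,[x,y]],$$
which is zero. A step involving two other legs does not change it either, by STU for fewer components. It vanishes on separated shuffles, so it always vanishes. The same argument proves AS and IHX.

Finally, a product can be separated by steps within its two factors. Each increment is then the value of $w$ on a product with fewer components, and is zero. ∎

### 5.3 Proofs of Theorem 1.2 and Corollary 1.3

The STU relation implies 4T. Modulo 4T, chord diagrams on the line and on the circle define the same abelian group [BN]. Since $w$ vanishes on products, it also satisfies 1T. So $w$ is a weight system on $\mathcal A_n$.

Reversal acts on a diagram with $l$ legs by reversing their order and multiplying by $(-1)^l$. Order the legs of $D_p$ in any way. By (5) and Lemma 5.1, $w$ takes the value 1 on this diagram and the value $(-1)^{m_p}=-1$ on its reverse. By STU, the diagram is an integral combination of chord diagrams. One of these chord diagrams $C$ must satisfy $w(\bar C)\ne w(C)$. This proves Theorem 1.2. ∎

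If $w$ is the symbol of an invariant $v$, then the difference between the values of $v$ on a knot and on its reverse has nonzero symbol. This proves Corollary 1.3 (1).

If $C-\bar C$ is nonzero in $\mathcal A_n\otimes\mathbb Q$, then Kontsevich's theorem gives a rational invariant detecting orientation. Otherwise $C-\bar C$ has finite order. That order is divisible by $p$, since $w(C-\bar C)\ne0$. This proves Corollary 1.3 (2). ∎

## 6 Knots in integral homology spheres

### 6.1 The filtration and the surgery map

Consider pairs $(M,J)$ of an oriented integral homology sphere and an oriented knot, up to homeomorphism. A *Y-link* is a disjoint union of Y-graphs, each consisting of a vertex, three edges and three framed leaves [GGP]. For a Y-link $G$ in $M\setminus J$, put
$$[M,J;G]=\sum_{G'\subset G}(-1)^{|G\setminus G'|}\,(M,J)_{G'},$$
where the sum is over the sublinks and the subscript denotes surgery. Let $F_k$ be the $R$-span of these brackets with $|G|\ge k$. Let $O\subset S^3$ be the unknot, and write $[G]=[S^3,O;G]$.

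To *realize* a Jacobi diagram $D$, embed it in $S^3\setminus O$ as an oriented ribbon graph. End its legs with parallel zero-framed meridians of $O$, and break every other edge by a Hopf pair of leaves. If $G$ is the resulting Y-link, then $\psi_k(D)$ is the class of $[G]$. It does not depend on the embedding.

The filtration $F_s(V)$ is defined in the same way for any compact oriented 3-manifold $V$. We use the following standard properties of the bracket of an $s$-component Y-link modulo $F_{s+1}(V)$, see [GGP, Section 4] and [H1].

- **(C1)** It is unchanged when an edge is slid along a framed knot.
- **(C2)** It is additive when a leaf is cut into two leaves along an arc.
- **(C3)** It changes sign under a half twist of an edge, and satisfies AS.
- **(C4)** It vanishes if a leaf has framing $0$ or $\pm1$ and bounds a disc whose interior misses the Y-link. For framing $0$ the vanishing is exact, because surgery on that component is trivial. For framing $\pm1$ one uses $\frac12\in R$.
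- **(C5)** It satisfies IHX.

### 6.2 Null Y-links

A closed curve in $S^3\setminus O$ is *null* if its linking number with $O$ is zero. A Y-link is null if all its leaves are null. Let $N_r\subset F_r$ be the span of the brackets $[G]$ with $G$ null and $|G|\ge r$. This is the filtration of Garoufalidis and Rozansky [GR].

Let $V\subset S^3\setminus O$ be a handlebody all of whose loops are null. Every Y-link in $V$ is null. Hence a relation among $s$-component Y-links modulo $F_{s+1}(V)$ gives a relation modulo $N_{r+1}$ when $r-s$ null Y-graphs outside $V$ are adjoined.

Take for $V$ a regular neighbourhood of the one or two Y-graphs involved in a move, together with the knot, arc or disc used in it. We conclude that (C1)–(C5) hold in $N_r/N_{r+1}$, provided that the knot in (C1) and the two leaves in (C2) are null. In particular, an edge may cross any edge or leaf.

Put $\mathcal E_r=\mathcal D_r(R[\,\cdot\,])$, which is zero for odd $r$. Write $t^c$ for the element of the group ring given by $c\in H^1(\Gamma)$, and put $t_e=t^{y_e}$.

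Two leaves of a null Y-link have an equivariant linking number in $\mathbb Z[t^{\pm1}]$, defined by lifting the Y-graphs to the infinite cyclic cover of $S^3\setminus O$. We normalize its sign so that the Hopf pair of a broken edge has linking number $1$ at $t=1$.

The next lemma is due to Garoufalidis and Rozansky [GR]; see also Garoufalidis and Levine [GL]. We include the argument to make the coefficient ring explicit.

**Lemma 6.1.** *For $r\ge1$ there is a surjection $\varphi_r\colon\mathcal E_r\to N_r/N_{r+1}$ with the following property. If $G$ is null and has $r$ components, then*
$$[G]\equiv\varphi_r\Big(\sum\ \Big(\Gamma,\prod_e f_e(t_e)\Big)\Big).$$
*The sum is over all pairings of the leaves of $G$. Here $\Gamma$ is the trivalent graph defined by the pairing, and $f_e$ is the equivariant linking number of the pair corresponding to $e$.*

*Proof.* To define $\varphi_r(\Gamma,t^c)$, realize $\Gamma$ by an embedding for which linking with $O$ induces the class $c$. Since $S^3\setminus O$ is homotopy equivalent to a circle, two such embeddings differ by isotopies, crossing changes and full twists. So the class of the bracket is well defined by (C1). It satisfies AS and IHX by (C3) and (C5).

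Let $G$ be null, and let $\ell$ be a leaf that does not belong to a small isolated Hopf pair. Contract $\ell$ by a generic homotopy in $S^3\setminus O$. Each crossing change alters $\ell$ by a band sum with a small meridian of the strand crossed. By (C2), $[G]$ is a sum of brackets in which $\ell$ is replaced by one of these meridians or by a small trivial circle.

The term with a trivial circle vanishes by (C2) and (C4). A meridian of $\ell$ itself becomes a trivial circle when $\ell$ is discarded. The term with a meridian of an edge vanishes by (C1) and (C4).

There remain the meridians $\mu$ of other leaves $\ell'$. Cut $\ell'$ into a small circle forming a Hopf pair with $\mu$, and a remaining leaf that misses the disc of $\mu$. The second term vanishes by (C4). Thus each crossing with $\ell'$ replaces $\ell,\ell'$ by an isolated Hopf pair. The signs and winding numbers of these crossings add up to the equivariant linking number of $\ell$ and $\ell'$.

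The other leaves have not changed. Repeating the procedure proves the formula, and hence surjectivity. ∎

### 6.3 Legs and winding numbers

**Lemma 6.2.** *There is a sign $\varepsilon$ with the following property. Let $\Gamma$ have $r$ vertices, let $j=\sum_ea_e$, and let $c\in H^1(\Gamma)$. Then $D(\Gamma,a)$ has a realization $G$ such that $[G]\in N_r$ and*
$$[G]\equiv\varepsilon^j\,\varphi_r\Big(\Gamma,\ t^c\prod_e(t_e-1)^{a_e}\Big)\pmod{N_{r+1}}.$$

*Proof.* Write $G=G_0\cup G_1$, where $G_0$ consists of the Y-graphs at the vertices of $\Gamma$. Along each edge $e$, the Y-link $G_1$ has a chain of $a_e$ Y-graphs, joining two leaves $\ell_e,\ell'_e$ of $G_0$. Choose the embedding so that this chain and these two leaves lie in standard position in a ball meeting $O$ in a trivial arc. Take disjoint balls for different edges.

Suppose that a member of a chain is omitted. Successive applications of (C4) remove the rest of that chain and leave a trivial zero-framed leaf of $G_0$. So the alternating sum over the sublinks of $G_0$ vanishes. It follows that $[G]=[(S^3,O)_{G_1};G_0]$.

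In the absence of $G_0$, each chain has a trivial leaf, so $(S^3,O)_{G_1}\cong(S^3,O)$. Under this identification $G_0$ becomes a Y-link $G_0^*$, which differs from $G_0$ only inside the balls.

Surgery on a Y-graph changes a strand through one leaf by the commutator of the other two leaves [H1, Section 2]. Hence $\ell_e$ becomes an iterated commutator of a meridian of $\ell'_e$ with $a_e$ meridians of $O$. Taking a commutator with a meridian of $O$ multiplies an equivariant linking number by $\varepsilon(t-1)$, up to a power of $t$. The sign $\varepsilon$ is the same each time, since the local picture is the same.

Thus $G_0^*$ is null, and $\ell_e,\ell_e'$ have linking number $t^{b_e}\varepsilon^{a_e}(t-1)^{a_e}$ for some integer $b_e$. Each leaf is null-homotopic in its own ball minus $O$, so leaves in different balls have linking number zero. We can prescribe the $b_e$ by winding the edges of $G_0$ around $O$. Now apply Lemma 6.1. ∎

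Let $I_r^j\subset\mathcal E_r$ be spanned by the $(\Gamma,f)$ with $f$ in the $j$th power of the augmentation ideal. Let $N_r^j\subset N_r$ be the inverse image of $\varphi_r(I_r^j)$. Then $N_r^0=N_r$. We record two consequences of Lemma 6.2.

**(a)** The module $N_r^j$ is spanned by $N_{r+1}$ and the brackets of Lemma 6.2 with $j$ legs. In particular, $N_r^j\subset F_{r+j}+N_{r+1}$.

Indeed, the augmentation ideal is generated by the elements $t_e-1$.

**(b)** Let $G_i$ be such realizations of diagrams $D_i$ with $j$ legs. If $\sum\lambda_iD_i=0$ in $B_{r+j,j}$, then $\sum\lambda_i[G_i]\in N_r^{j+1}$.

Indeed, $y_e\mapsto t_e-1$ induces the natural isomorphism from $\mathrm{Sym}^j$ to the $j$th graded quotient of the group ring. So it defines a map $\mathcal D_r(\mathrm{Sym}^j)\to I_r^j/I_r^{j+1}$. Compose this map with $\pi$.

### 6.4 Comparing the two filtrations

Put $B_k^{\ge r}=\bigoplus_{j\le k-r}B_{k,j}$.

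**Lemma 6.3.** *Suppose that $\psi_k$ is injective for all $k\le k_0$. If $r\ge1$, $k\le k_0$ and $z\in N_r\cap F_k$, then the class of $z$ in $F_k/F_{k+1}$ belongs to $\psi_k(B_k^{\ge r})$.*

*Proof.* If $r>k$, the class is zero. We use descending induction on $r$, for all $k\le k_0$ simultaneously.

Suppose that $z\in N_r^j$ with $r+j\le k$; this holds for $j=0$. By (a),
$$z=\sum\lambda_i[G_i]+z',\qquad z'\in N_{r+1},$$
where $G_i$ realizes a diagram $D_i\in B_{r+j,j}$. Both $z$ and the $[G_i]$ lie in $F_{r+j}$, so $z'$ does too. By the induction hypothesis, the class of $z'$ in $F_{r+j}/F_{r+j+1}$ is $\psi_{r+j}(D')$ for some $D'\in B_{r+j}^{\ge r+1}$.

If $r+j=k$, we are done. If $r+j<k$, the class of $z$ in degree $r+j$ is zero. Injectivity gives $\sum\lambda_iD_i+D'=0$. The $D_i$ have $j$ legs, whereas the terms of $D'$ have fewer. Hence $\sum\lambda_iD_i=0$, and (b) gives $z\in N_r^{j+1}$. Repeat the argument with $j+1$ in place of $j$. ∎

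### 6.5 Proof of Theorem 1.4

Apply the main lemma with $U(H)=R[H]$. Every $c\in H$ is a multiple of a primitive vector, so it is fixed by some $g\in\mathrm{GL}(H)$ of determinant $-1$. In the quotient of Theorem 2.2 we get $t^c=-t^c$, so this quotient is zero. Therefore
$$(K,f)=(K,\bar f)\quad\text{in }\mathcal E_4,\qquad\text{for all }f\in R[H].\tag{7}$$

Put $m=m_p$ and $k_0=m+4$. Let $f$ be obtained from the monomial $P_p$ by replacing each $y_i$ with $t^{y_i}-1$. Since $m$ is odd, $f+\bar f$ lies in the $(m+1)$st power of the augmentation ideal. By (7),
$$(K,f)=\tfrac12(K,f+\bar f)\in I_4^{m+1}.$$

Let $G$ be the realization of $D_p$ given by Lemma 6.2 with $c=0$. By (a),
$$[G]\in N_4^{m+1}\subset F_{k_0+1}+N_5.$$
Thus $\psi_{k_0}(D_p)$ is represented by an element of $N_5\cap F_{k_0}$.

Assume that $\psi_k$ is injective for all $k\le k_0$. Lemma 6.3 gives $\psi_{k_0}(D_p)\in\psi_{k_0}(B_{k_0}^{\ge5})$, and hence $D_p\in B_{k_0}^{\ge5}$. But $D_p$ has $k_0-4$ legs, so $D_p=0$ in $B_{k_0}$.

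On the other hand, $W$ induces an $R$-linear form with values in $R/pR$, and (5) shows that it takes the value 1 on $D_p$. Since $p$ is not invertible, $R/pR\ne0$. This contradiction proves the first assertion.

A ring containing $\frac12$ in which every odd prime is invertible is a $\mathbb Q$-algebra. The second assertion therefore follows from the first and from the rational case [CHM]. ∎

## 7 Remaining questions

### 7.1 Homology spheres without knots

Our diagrams have legs, and we do not know whether they remain nonzero when the legs are closed up by surgery on the knot. Habiro's original question, about an integral universal invariant of closed homology spheres, is therefore not settled here. Theorem 1.4 shows that such an invariant, if it inverts the surgery map, cannot be extended to knots with the same property, even after 2 is inverted.

### 7.2 The Vassiliev filtration

We do not decide which alternatives hold in Corollary 1.3. In particular, we have not constructed a Vassiliev invariant that detects the orientation of a knot.

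The proof of Lemma 6.3 uses the grading of $B_k$ by the number of legs. Over $\mathbb Z$, the group $\mathcal A_n$ carries only a filtration by this number, so the proof does not apply to it. The weight system $w$ of Section 5 is an explicit test case. If it integrates, then finite type invariants modulo $p$ detect orientation. If it does not, then Kontsevich's theorem fails modulo $p$ for knots in $S^3$.
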